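\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\title{The regularizing property of the $2D$-eikonal equation\\ in all critical Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Ignat's conjecture: if a planar solution of the eikonal equation has gradient in $W^{1/p,p}_{loc}$ for some finite $p$, then the gradient is locally Lipschitz away from a locally finite set of vortices. It suffices that its mean oscillation vanishes at $\h^1$-almost every point. In the slightly larger space $B^{1/p}_{p,c_0}$ the conclusion fails exactly when $p>3$.
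\end{abstract}

\section{Introduction}

If a locally Lipschitz function $\psi$ solves $|\nabla\psi|=1$ a.e.\ in an open set $\Om\subset\R^2$, then the field $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ satisfies
\begin{equation}\label{eik}
|u|=1\ \text{ a.e. in }\Om,\qquad \nabla\cdot u=0\ \text{ in }\mathcal D'(\Om).
\end{equation}
We call any measurable field satisfying \eqref{eik} a \emph{solution}. On each ball contained in $\Om$, a solution has a $1$-Lipschitz stream function $\psi$. The two basic singular solutions are the vortex $x^\perp/|x|$ and the wall $\nabla^\perp g_\beta$, where
\begin{equation}\label{wall}
g_\beta(x)=x_1\cos\beta-|x_2|\sin\beta,\qquad 0<\beta<\pi .
\end{equation}
We say that a solution is \emph{regular} if it is locally Lipschitz outside a locally finite subset of $\Om$ and if, for each point $P$ of that set, $u(x)=\pm(x-P)^\perp/|x-P|$ in every convex neighborhood of $P$ in $\Om$.

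The spaces $W^{1/p,p}_{loc}$ contain the vortex but no wall. Ignat \cite{Ig} proved that solutions in these spaces are regular for $p\le2$, and conjectured that the underlying kinetic formulation holds for every $p$ (see \cite[Remark 2]{DI}). De Lellis and Ignat \cite{DI} reached $p\le3$. We prove the conjecture, under a hypothesis which is also necessary. Let $S_u$ be the set of points $x\in\Om$ at which the mean oscillation
\[
\fint_{B_r(x)}\Big|u-\fint_{B_r(x)}u\Big|
\]
does not tend to $0$ as $r\downarrow0$.

\begin{thm}\label{t:main}
A solution $u$ is regular if and only if $\h^1(S_u)=0$. In particular, every solution which belongs to $W^{1/p,p}_{loc}(\Om,\R^2)$ for some $p\in[1,\infty)$ is regular.
\end{thm}

The proof in \cite{DI} rests on the commutator estimate of Constantin, E and Titi \cite{CET}. It works equally well if $W^{1/p,p}$, $p\le3$, is replaced by the Besov condition $B^{1/p}_{p,c_0}$, that is,
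\begin{equation}\label{c0}
\lim_{h\to0}\frac1{|h|}\int_{\Om\cap(\Om-h)}|u(x+h)-u(x)|^p\,dx=0 .
\end{equation}
This condition excludes walls for every $p$. Our second result shows that it nevertheless gives no rigidity beyond $p=3$.

\begin{thm}\label{t:flex}
Let $p>3$ and let $\Om$ be a square. Every $1$-Lipschitz function on $\Om$ is a uniform limit of stream functions of solutions satisfying \eqref{c0}. In particular, \eqref{c0} does not imply that a solution is regular.
\end{thm}

The restriction on $p$ can also be removed for Burgers' equation
\begin{equation}\label{burg}
v_t+\big(\tfrac12v^2\big)_s=0,
\end{equation}
which was treated in \cite[Theorem 2]{DI} for $v\in L^4\cap L^3_tW^{1/3,3}_s$.

\begin{thm}\label{t:burg}
Let $I,J$ be bounded open intervals and let $v\in L^2(I\times J)$ solve \eqref{burg} in the sense of distributions. Assume that $v(t,\cdot)\in VMO(J)$ for a.e.\ $t$ and that $\int_I\|v(t,\cdot)\|^2_{BMO(J)}\,dt<\infty$. Then $v$ is locally Lipschitz. This applies to all solutions in $L^2(I,W^{1/p,p}(J))$, $1\le p<\infty$.
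\end{thm}

\begin{rem}
\begin{enumerate}
\item[i)] Walls belong to $W^{s,p}_{loc}$ when $sp<1$. So all solutions in $W^{s,p}_{loc}$ are regular if and only if $sp\ge1$.

\item[ii)] Continuous solutions are known to be locally Lipschitz \cite{Daf,CC,Ig2}. Caffarelli and Crandall \cite{CC} also classified entire stream functions which are differentiable off a closed $\h^1$-null set. In Theorem \ref{t:main} the set $S_u$ could a priori be dense.

\item[iii)] Lamy, Lorent and Peng \cite{LLP} proved regularity in $B^{1/3}_{6,\infty}$ and conjectured it in $B^{1/3}_{p,\infty}$ for $p>3$. The strongest earlier result we know of is the concentration theorem of Tan, Wang and Wu \cite{TWW}. It implies that conjecture, and it gives Theorem \ref{t:main} under the additional assumption that the two Jin--Kohn entropy productions are Radon measures. By \cite{GL,TWW}, this assumption is equivalent to $u\in B^{1/3}_{3,\infty,loc}$. For $p>3$, the space $W^{1/p,p}\cap L^\infty$ does not embed in $B^{1/3}_{3,\infty,loc}$.

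\item[iv)] By embedding, Theorem \ref{t:main} covers $B^{s}_{p,q}$ when $sp>1$, and when $sp=1$ and $q\le p$. We do not decide the case $sp=1$, $3<p<q<\infty$, which lies between Theorems \ref{t:main} and \ref{t:flex}.
\end{enumerate}
\end{rem}

Theorem \ref{t:main} follows from a bound on the entropy production of an arbitrary solution by a weighted length of $S_u$. This is Theorem \ref{t:ent} below. It also characterizes the solutions of finite entropy production.

\section{Entropies and the defect of characteristics}

\begin{df}[\cite{DKMO}]
An entropy is a map $\Phi\in C^\infty(\Ss^1,\R^2)$ with $e^{i\theta}\cdot\frac{d}{d\theta}\Phi(e^{i\theta})=0$ for all $\theta$. Its production is the distribution $\nabla\cdot[\Phi(u)]$. We call $\Phi$ normalized if $\|\Phi\|_{C^2}\le1$.
\end{df}

We use three known results. The last one is needed only for the converse part of Theorem \ref{t:ent}.

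\begin{enumerate}
\item[(A)] (Jabin, Otto and Perthame \cite[Theorem 1.3]{JOP}; see also \cite[Section 4]{DI}.) If all entropy productions of a solution $u$ vanish, then the kinetic equation $\xi\cdot\nabla\one_{\{u\cdot\xi>0\}}=0$ holds for every $\xi\in\Ss^1$, and $u$ is regular.

\item[(B)] (The compensated compactness argument of DeSimone, Kohn, M\"uller and Otto \cite{DKMO}; see also \cite{ADM}.) If $u_k$ are solutions and $\{\nabla\cdot[\Phi(u_k)]\}_k$ is precompact in $H^{-1}_{loc}$ for every entropy $\Phi$, then $\{u_k\}$ is precompact in $L^1_{loc}$.

\item[(C)] (De Lellis and Otto \cite{DO}.) If all entropy productions of a solution $u$ are Radon measures, there is a countably $1$-rectifiable set $J_u$, with normal $n$, such that $\h^1(S_u\setminus J_u)=0$, $u$ has one-sided $L^1$ traces $u^\pm$ at $\h^1$-a.e.\ point of $J_u$, and
$\nabla\cdot[\Phi(u)]\res J_u=n\cdot(\Phi(u^+)-\Phi(u^-))\,\h^1\res J_u$.
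\end{enumerate}

If $u=\nabla^\perp\psi$ is smooth in $B_r(x)$, the characteristic through $x$ is a diameter along which $\psi$ has slope one. For a general solution we measure the failure of this property.

\begin{df}
For a $1$-Lipschitz function $\psi$ we define the defect $d_r$, its density $\kappa$ and the Borel measure $\lambda$ by
\[
d_r(x)=2r-\osc_{B_r(x)}\psi,\qquad \kappa(x)=\limsup_{r\downarrow0}\frac{d_r(x)}r,\qquad \lambda=\kappa^{3/2}\,\h^1 .
\]
For a solution $u$ they are defined through its local stream functions.
\end{df}

The defect is nonnegative, continuous in $(x,r)$ and nondecreasing in $r$. For a solution we have
\begin{equation}\label{kappa0}
\kappa=0\quad\text{in }\Om\setminus S_u .
\end{equation}
Indeed, if $x\notin S_u$, every uniform limit of $y\mapsto(\psi(x+ry)-\psi(x))/r$ on $B_1$ as $r\downarrow0$ is linear with unit gradient. For the wall \eqref{wall} with $\beta\le\pi/2$ one finds $\kappa=1-\cos\beta$ on the axis, so that $\kappa^{3/2}$ is comparable to the cube of the jump. Finally, if $u$ is regular in $B_R(x)$, there is $b\in[0,\infty]$ such that
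\begin{equation}\label{dreg}
d_r(x)=(r-b)_+\qquad\text{for }0<r\le R .
\end{equation}
If the ball contains a vortex $P$, then $\psi=c\pm|\cdot-P|$ there and $b=|x-P|$. Otherwise the integral curve of $\nabla\psi$ through $x$ shows that $d_r(x)=0$.

\begin{thm}[Entropy bound]\label{t:ent}
There is a universal constant $C$ with the following property. If $u$ is a solution and $\lambda$ is locally finite in $\Om$, then every entropy production is a Radon measure and
\begin{equation}\label{bound}
\big|\nabla\cdot[\Phi(u)]\big|\le C\|\Phi\|_{C^2}\,\lambda .
\end{equation}
Conversely, if all entropy productions are Radon measures, then $\lambda$ is locally finite and comparable to $|u^+-u^-|^3\,\h^1\res J_u$.
\end{thm}

The two parts together show that if all entropy productions are measures, they are concentrated on $J_u$. This consequence is not new. It was conjectured in \cite{DO} and proved in \cite{TWW} by a different, Lagrangian method, after the work of Marconi \cite{Ma} on Burgers' equation and partial results of Lamy and Marconi \cite{LM}. What is new, and essential for Theorem \ref{t:main}, is that \eqref{bound} assumes nothing about the entropy productions.

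The proof is based on two estimates. In both, $\psi:\R^2\to\R$ is $1$-Lipschitz, $z\in\R^2$, $\tau>0$ and $C$ is universal. We write $\|\zeta\|_\tau=\|\zeta\|_\infty+\tau\|\nabla\zeta\|_\infty$. The first estimate takes the place of the commutator estimate.

\begin{pro}\label{p:ent}
Assume that $|\nabla\psi|=1$ a.e.\ in $B_{2\tau}(z)$ and let $u=\nabla^\perp\psi$. For every normalized entropy $\Phi$ and every $\zeta\in C^\infty_c(B_\tau(z))$,
\[
\Big|\int\Phi(u)\cdot\nabla\zeta\,dx\Big|\le C\|\zeta\|_\tau\,\frac1{\tau^2}\int_{B_{2\tau}(z)}d_\tau\,dx .
\]
\end{pro}

The second estimate says that the defect has only two sources: the measure $\lambda$ and the local extrema of $\psi$. We call a ball $\overline B_\rho(P)$, $\rho>0$, \emph{extremal} if $\psi(P)$ is the maximum or the minimum of $\psi$ on it. In that case
\begin{equation}\label{extr}
d_s(P)\ge s\qquad\text{for }0<s\le\rho .
\end{equation}
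Let $E_\tau(x)$ be the ($\sigma$-compact) set of all $r\in(0,\tau)$ such that $r=|P-x|+\rho$ for some extremal ball $\overline B_\rho(P)$.

\begin{pro}\label{p:def}
We have
\[
\frac1{\tau^2}\int_{B_{2\tau}(z)}d_\tau\,dx\le C\lambda(B_{3\tau}(z))+C\sup_{x\in B_{2\tau}(z)}|E_\tau(x)| .
\]
\end{pro}

Proposition \ref{p:ent} combines the entropy identity of \cite{DKMO} with the regularization of Lasry and Lions \cite{LL}. Weak solutions of Burgers' equation were compared with viscosity solutions in \cite{DOW,LO}. The idea of finding characteristics by maximizing $\psi$ over growing balls, used for Proposition \ref{p:def}, comes from the differentiable case \cite{CC,Ig2}. The local extrema will be controlled by a Baire category argument of Looman--Menchoff type.

\section{Proofs of Proposition \ref{p:ent} and Proposition \ref{p:def}}

We split $d_r=d_r^++d_r^-$, where
\[
d^+_r(x)=r+\psi(x)-\max_{\overline B_r(x)}\psi,\qquad d^-_r(x)=r-\psi(x)+\min_{\overline B_r(x)}\psi .
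\]
Both terms are nonnegative and nondecreasing in $r$. They are exchanged when $\psi$ is replaced by $-\psi$.

\begin{proof}[Proof of Proposition \ref{p:ent}]
By scaling we take $z=0$ and $\tau=1$. Set $A=\int_{B_2}d_1\,dx$.

\step{Step 1. Regularization of $\psi$.} For $0<t\le\frac12$ define the $1$-Lipschitz functions
\[
\phi_0(x)=\sup_y\Big(\psi(y)-\frac{|x-y|^2}2\Big)-\frac12,\qquad
\phi_t(x)=\inf_y\Big(\phi_0(y)+\frac{|x-y|^2}{2t}\Big)+\frac t2 .
\]
The Lipschitz bound gives $\phi_0\le\psi$ and $\phi_0\le\phi_t$. Restricting $y$ to $\overline B_1(x)$ in the supremum and to $\overline B_t(x)$ in the infimum, we get
\[
\psi-d_1^+\le\phi_0\le\phi_t\le\psi+d_t^-\le\psi+d_1^- .
\]
By the Hopf--Lax formula \cite[Section 3.3]{Ev}, $\phi_t(x)$ is Lipschitz on $[0,\frac12]\times\R^2$ and $2\partial_t\phi_t=1-|\nabla\phi_t|^2\ge0$ a.e. Hence
\[
\int_0^{1/2}\!\!\int_{B_2}\big(1-|\nabla\phi_t|^2\big)\,dx\,dt=2\int_{B_2}(\phi_{1/2}-\phi_0)\,dx\le2A .
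\]
We fix $t\in[\frac14,\frac12]$ for which the inner integral is at most $8A$, and set $\phi=\phi_t$ and $w=\nabla^\perp\phi$.

We recall from \cite{LL} why $\phi\in C^{1,1}$. The function $\phi-\frac{|x|^2}{2t}$ is an infimum of affine functions, hence concave. The function $\phi+\frac{|x|^2}{2(1-t)}$ is convex, because up to a constant it is the infimum over $y$ of the jointly convex function
\[
\Big(\phi_0(y)+\frac{|y|^2}2\Big)+\Big(\frac{|x-y|^2}{2t}+\frac{|x|^2}{2(1-t)}-\frac{|y|^2}2\Big).
\]
Here the first bracket is a supremum of affine functions and the second is a nonnegative quadratic form. To summarize,
\begin{equation}\label{reg}
|w|\le1,\qquad|Dw|\le C,\qquad\int_{B_2}|\psi-\phi|\le A,\qquad\int_{B_2}(1-|w|^2)\le8A .
\end{equation}

\step{Step 2. Distance from $u$ to $w$.} Since $|u|=1$ in $B_2$, we have there
\begin{equation}\label{quad}
|u-w|^2=1-|w|^2-2w\cdot(u-w)=1-|w|^2-2\nabla\phi\cdot\nabla(\psi-\phi).
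\end{equation}
Multiply by a cut-off function $\chi\in C_c^\infty(B_2,[0,1])$ equal to $1$ on $B_1$ and integrate by parts. By \eqref{reg},
\begin{equation}\label{L2}
\int_{B_1}|u-w|^2\le8A+2\int_{B_2}|\psi-\phi|\,|\nabla\cdot(\chi\nabla\phi)|\le CA .
\end{equation}

\step{Step 3. The entropy production.} As in \cite{DKMO,DI}, extend $\Phi$ by $\tilde\Phi(y)=f(|y|)\Phi(y/|y|)$, with a fixed $f\in C_c^\infty((\frac12,2))$ such that $f(1)=1$. The entropy condition means that $D\tilde\Phi(y)y^\perp=\gamma(y)y^\perp$ for a scalar function $\gamma$. Therefore
\[
D\tilde\Phi(y)=\gamma(y)\,\mathrm{Id}-2\Psi(y)\otimes y,\qquad \|\tilde\Phi\|_{C^2}+\|\gamma\|_{C^1}+\|\Psi\|_{C^1}\le C,
\]
for a suitable vector field $\Psi$. As $w$ is Lipschitz and divergence-free, it follows that $\nabla\cdot[\tilde\Phi(w)]=\Psi(w)\cdot\nabla(1-|w|^2)$. Taylor's formula and \eqref{quad} give
\[
\Phi(u)=\tilde\Phi(w)+\gamma(w)\nabla^\perp(\psi-\phi)+R,\qquad|R|\le C\big(|u-w|^2+1-|w|^2\big).
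\]
We multiply by $\nabla\zeta$ and integrate the first two terms by parts:
\[
\int\Phi(u)\cdot\nabla\zeta=\int(1-|w|^2)\,\nabla\cdot[\zeta\Psi(w)]-\int(\psi-\phi)\,\nabla^\perp[\gamma(w)]\cdot\nabla\zeta+\int R\cdot\nabla\zeta .
\]
By \eqref{reg} and \eqref{L2}, each term is at most $C\|\zeta\|_\tau A$ in absolute value.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:def}]
It is enough to treat $d^+_\tau$, and we may assume $\lambda(B_{3\tau}(z))<\infty$. Consider the Borel set
\[
\Gamma=\Big\{(x,y):\ 0<|x-y|<\tau,\quad\psi\le\psi(y)\text{ on }\overline B_{|x-y|}(x)\Big\}
\]
and its sections $\Gamma_x=\{y:(x,y)\in\Gamma\}$ and $\Gamma^y=\{x:(x,y)\in\Gamma\}$.

\step{Step 1. A pointwise bound.} Fix $x$ and let $M(r)=\max_{\overline B_r(x)}\psi$. This function is nondecreasing and $1$-Lipschitz, and $d^+_\tau(x)=\int_0^\tau(1-M')\,dr$. Let $r\in(0,\tau)\setminus E_\tau(x)$ be a point of differentiability of $M$, and let $y$ maximize $\psi$ on $\overline B_r(x)$. Then $|y-x|=r$, since otherwise $\overline B_{r-|y-x|}(y)$ would be extremal. Thus $y\in\Gamma_x$. For $s>0$,
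\[
M(r+s)\ge\max_{\overline B_s(y)}\psi=M(r)+s-d_s^+(y),
\]
so that $1-M'(r)\le\kappa(y)$. Hence, for each $t>0$, the set of such $r$ with $1-M'(r)>t$ is contained in the image of $\Gamma_x\cap\{\kappa>t\}$ under the $1$-Lipschitz map $y\mapsto|y-x|$. Comparing measures and integrating in $t$, we obtain
\begin{equation}\label{point}
d_\tau^+(x)\le|E_\tau(x)|+\int_{\Gamma_x}\kappa\,d\h^1 .
\end{equation}

\step{Step 2. The set $\Gamma^y$ lies in a thin sector.} Let $x,x'\in\Gamma^y$, and let $\nu,\nu'$ be the unit vectors in the directions of $y-x$ and $y-x'$. As $h\to0$,
\[
\psi(y+h)-\psi(y)\le\dist\big(y+h,\overline B_{|x-y|}(x)\big)\le(h\cdot\nu)_++o(|h|),
\]
and the same holds with $\nu'$. Since $\min(h\cdot\nu,h\cdot\nu')\le\frac12|\nu+\nu'||h|$, we deduce that
\[
\kappa(y)\ge1-\frac{|\nu+\nu'|}2\ge\frac12\Big(1-\frac{|\nu+\nu'|^2}4\Big)=\frac{|\nu-\nu'|^2}8 .
\]
Therefore $|\Gamma^y|\le C\tau^2\kappa(y)^{1/2}$.

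\step{Step 3. Integration in $x$.} The measure $\h^1$ is $\sigma$-finite on $\{\kappa>0\}\cap B_{3\tau}(z)$. By Tonelli's theorem and Step 2,
\[
\int_{B_{2\tau}(z)}\int_{\Gamma_x}\kappa\,d\h^1\,dx\le\int_{B_{3\tau}(z)}\kappa(y)\,|\Gamma^y|\,d\h^1(y)\le C\tau^2\lambda(B_{3\tau}(z)).
\]
Together with \eqref{point} this proves the proposition.
\end{proof}

\section{Proofs of Theorem \ref{t:ent} and Theorem \ref{t:main}}

We need two lemmas. The first says that a small defect at one point forces a small defect nearby. From now on $\delta=2^{-12}$.

\begin{lem}\label{l:flat}
Let $\psi:\R^2\to\R$ be $1$-Lipschitz. If $d_r(z)\le\delta r$ for $r=64\ell$, then $d_\ell(P)\le\ell/16$ for every $P\in\overline B_\ell(z)$.
\end{lem}

\begin{proof}
Take $z=0$ and $\ell=1$. Let $x_+$ and $x_-$ be a maximum and a minimum point of $\psi$ on $\overline B_{64}$. Then
\[
|x_+-x_-|\ge\psi(x_+)-\psi(x_-)\ge128-\tfrac1{64}.
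\]
Hence $|x_\pm|\ge63$ and, by the parallelogram identity, $|x_++x_-|\le2$. It follows that $|x_+-P|^2+|x_--P|^2\le2\cdot64^2+6$, and so $|x_+-P|+|x_--P|\le128+\frac3{64}$. Let $P_\pm$ be the point of the segment $[P,x_\pm]$ at distance $1$ from $P$. Then
\[
\psi(P_+)-\psi(P_-)\ge\psi(x_+)-\psi(x_-)-|x_+-P|-|x_--P|+2\ge2-\tfrac1{16}.\qedhere
\]
\end{proof}

By \eqref{dreg}, the ratio $d_r/r$ of a regular solution cannot decrease as $r$ grows. The second lemma is a stable form of this fact.

\begin{lem}\label{l:cost}
There is a universal $\eta>0$ with the following property. Let $u$ be a solution in $B_{2s}(P)$ with $d_s(P)\ge s/2$ and $d_{2s}(P)\le s$. Then there is no measurable set $U$ such that $|U\cap B_{2s}(P)|\le\eta s^2$ and
\[
\big|\nabla\cdot[\one_{U^c}\Phi(u)]\big|(B_{2s}(P))\le\eta s\quad\text{for every normalized entropy }\Phi .
\]
\end{lem}

\begin{proof}
Take $P=0$ and $s=1$, and suppose that there are counterexamples $u_k=\nabla^\perp\psi_k$, $U_k$ with $\eta=1/k$ and $\psi_k(0)=0$. Let $\Phi$ be an entropy. The distributions $\nabla\cdot[\one_{U_k^c}\Phi(u_k)]$ are bounded in $W^{-1,\infty}$ and tend to $0$ in total variation. By Murat's lemma \cite{Mu} they tend to $0$ in $H^{-1}_{loc}(B_2)$. Moreover $\one_{U_k}\Phi(u_k)\to0$ in $L^2(B_2)$. Hence $\nabla\cdot[\Phi(u_k)]\to0$ in $H^{-1}_{loc}(B_2)$.

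By (B), along a subsequence $u_k$ converges in $L^1(B_2)$ and $\psi_k$ converges uniformly. The limit is a solution without entropy production, so it is regular by (A). It satisfies $d_1(0)\ge\frac12$ and $d_2(0)\le1$. In \eqref{dreg} these inequalities mean $b\le\frac12$ and $b\ge1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ent}]
Assume that $\lambda$ is locally finite. Let $\omega$ be an open subset of a ball $B\subset\subset\Om$. By outer regularity, \eqref{bound} follows once we prove
\begin{equation}\label{goal}
\big|\nabla\cdot[\Phi(u)]\big|(\omega)\le C\lambda(\omega)
\end{equation}
for all such $\omega$ and all normalized $\Phi$. We extend a stream function of $u$ in $B$ to a $1$-Lipschitz function $\psi$ on $\R^2$. This does not change $\kappa$ in $B$.

\step{Step 1. Removing the points of large defect.} The set $S=\{x\in\omega:\kappa(x)\ge\delta\}$ satisfies $\h^1(S)\le\delta^{-3/2}\lambda(\omega)$. Given $\eps>0$, cover it by countably many open balls $B^i=B_{r_i}(x_i)$ with $r_i<\eps$ and $\sum_ir_i\le\h^1(S)+\eps$. Set
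\[
U=\bigcup_iB^i,\qquad V_\Phi=\one_{U^c}\Phi(u),\qquad\mu=\Big(\lambda+\sum_i\h^1\res\partial B^i\Big)\res\omega .
\]
We claim that, for a universal constant $C_*\ge1$ to be fixed in Step 4,
\begin{equation}\label{claim}
\Big|\int V_\Phi\cdot\nabla\zeta\,dx\Big|\le C_*\int|\zeta|\,d\mu\quad\text{for all normalized }\Phi
\end{equation}
and all $\zeta\in C_c^\infty(\omega)$. Since $\mu(\omega)\le C(\lambda(\omega)+\eps)$ and $|U|\le\pi\eps\sum_ir_i$, letting $\eps\to0$ then gives \eqref{goal}. Below, the constants $C$ do not depend on $C_*$.

\step{Step 2. Baire's theorem.} Let $W$ be the union of all open sets $O\subset\omega$ such that \eqref{claim} holds for every $\zeta\in C_c^\infty(O)$. By a partition of unity, \eqref{claim} holds for every $\zeta\in C_c^\infty(W)$. Suppose that the relatively closed set $Z=\omega\setminus W$ is not empty. As $V_\Phi=0$ in $U$, we have $Z\cap U=\emptyset$, and so $\kappa<\delta$ on $Z$. Thus the locally compact space $Z$ is the union of its closed subsets $\{z\in Z:d_r(z)\le\delta r\text{ for all }r\le1/k\}$, $k\ge1$. By Baire's theorem there are $r_*>0$ and an open ball $B_*\subset\subset\omega$ which meets $Z$ such that
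\begin{equation}\label{baire}
d_r(z)\le\delta r\qquad\text{for all }z\in Z\cap B_*\text{ and }r\le r_* .
\end{equation}
We will reach a contradiction by proving that $B_*\subset W$.

\step{Step 3. An estimate near $Z$.} Let $z\in Z$ and $\tau\le r_*/192$ be such that $G=B_{7\tau}(z)\subset B_*$. We show that, for $\zeta\in C_c^\infty(B_\tau(z))$ and normalized $\Phi$,
\begin{equation}\label{local}
\Big|\int V_\Phi\cdot\nabla\zeta\,dx\Big|\le C\|\zeta\|_\tau\big(\mu(G)+C_*\mu(G\cap W)\big).
\end{equation}
Let $\mathcal I$ be the set of indices $i$ such that $B^i$ meets $B_{4\tau}(z)$. Suppose first that $r_i\ge\tau$ for some $i\in\mathcal I$. Since $z\notin B^i$, the circle $\partial B^i$ meets $B_{4\tau}(z)$, and therefore $\mu(G)\ge\tau$. In this case \eqref{local} follows from $|V_\Phi|\le1$.

Now suppose that $r_i<\tau$ for all $i\in\mathcal I$. The corresponding circles lie in $G$, so $2\pi\sum_{i\in\mathcal I}r_i\le\mu(G)$ and $|U\cap B_\tau(z)|\le\tau\mu(G)$. We may thus replace $V_\Phi$ by $\Phi(u)$ in \eqref{local}. By Propositions \ref{p:ent} and \ref{p:def}, it remains to prove that
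\begin{equation}\label{Ebound}
|E_\tau(x)|\le C\big(\mu(G)+C_*\mu(G\cap W)\big)\qquad\text{for }x\in B_{2\tau}(z).
\end{equation}

Let $\overline B_\rho(P)$ be an extremal ball with $P\in B_{3\tau}(z)$. By \eqref{extr} we have $\kappa(P)\ge1$, so $P\notin Z$. Thus $\ell=\dist(P,Z)$ belongs to $(0,3\tau)$ and is attained at a point of $Z\cap G$, and $B_\ell(P)\subset G\cap W$. Lemma \ref{l:flat} and \eqref{baire} give $d_\ell(P)\le\ell/16$. In particular $\rho<\ell$. By \eqref{extr} there is a largest $s\in[\rho,\ell]$ with $d_s(P)\ge s/2$. Since $d_s\le d_\ell$, we have $s\le\ell/8$, and then $d_{2s}(P)<s$ by maximality. There are two cases.

(i) The ball $B_{2s}(P)$ meets some $B^i$ with $r_i\ge s$. Then $i\in\mathcal I$ and $\overline B_\rho(P)\subset B_{4r_i}(x_i)$.

(ii) Every $B^i$ which meets $B_{2s}(P)$ has $r_i<s$. The boundaries of these balls lie in $B_{4s}(P)$, so $|U\cap B_{2s}(P)|\le s\,\mu(B_{4s}(P))$. As $B_{4s}(P)\subset G\cap W$, we also have $|\nabla\cdot V_\Phi|(B_{2s}(P))\le C_*\mu(B_{4s}(P))$ for all normalized $\Phi$. Lemma \ref{l:cost} therefore yields
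\[
\eta s\le C_*\mu(B_{4s}(P)).
\]

Apply Vitali's covering lemma to all the balls $B_{4s}(P)$ arising in case (ii). It shows that the union of the extremal balls centered in $B_{3\tau}(z)$ is covered by countably many balls whose radii add up to at most
\[
4\sum_{i\in\mathcal I}r_i+20\,\eta^{-1}C_*\mu(G\cap W).
\]
For $x\in B_{2\tau}(z)$, the set $E_\tau(x)$ is contained in the image of this union under $y\mapsto|y-x|$. This proves \eqref{Ebound}, and hence \eqref{local}.

\step{Step 4. Proof of \eqref{claim}.} Fix $\zeta\in C_c^\infty(B_*)$ and let $\tau$ be small. Take a partition of unity $\chi_j\in C_c^\infty(B_{\tau/2}(\tau j/2),[0,1])$, $j\in\mathbb Z^2$, with $|\nabla\chi_j|\le C/\tau$. The functions $\chi_j\zeta$ whose support is contained in $W$ contribute at most $C_*\int_W|\zeta|\,d\mu$ in total to the left-hand side of \eqref{claim}.

For every other $j$, choose $z_j\in Z\cap\supp(\chi_j\zeta)$ and apply \eqref{local} to $\chi_j\zeta$, with $G_j=B_{7\tau}(z_j)$. We have $\|\chi_j\zeta\|_\tau\le C(\inf_{G_j}|\zeta|+\tau\|\nabla\zeta\|_\infty)$. The balls $G_j$ have bounded overlap and lie in the $7\tau$-neighborhood $K_\tau$ of the compact set $Z\cap\supp\zeta$. Hence
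\[
\Big|\int V_\Phi\cdot\nabla\zeta\,dx\Big|\le C_*\int_W|\zeta|\,d\mu+C_0\int_{K_\tau}\big(|\zeta|+\tau\|\nabla\zeta\|_\infty\big)(1+C_*\one_W)\,d\mu,
\]
where $C_0$ is universal and does not depend on $C_*$. Since $\mu$ is finite and $Z\cap W=\emptyset$, the last integral tends to $\int_Z|\zeta|\,d\mu$ as $\tau\to0$. With the choice $C_*=\max(C_0,1)$ we obtain \eqref{claim} for all $\zeta\in C_c^\infty(B_*)$. So $B_*\subset W$, which is the desired contradiction. This proves \eqref{bound}.

\step{Step 5. The converse.} Assume that all entropy productions are Radon measures. By (C) and \eqref{kappa0}, $\lambda$ is concentrated on the points of $J_u$ with distinct traces. At such a point $n\cdot u^+=n\cdot u^-$. Orienting $n$ suitably, we can write $n=e^{i\theta_0}$ and $\{u^+,u^-\}=\{e^{i(\theta_0\pm\beta)}\}$ with $0<\beta\le\pi/2$. The blow-up of $\psi$ is $\pm g_\beta$ in suitable coordinates. Thus $\kappa=1-\cos\beta$, which is comparable to $|u^+-u^-|^2=4\sin^2\beta$.

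Let $\Phi_1,\Phi_2$ be entropies whose angular derivatives at $y=e^{i\theta}$ are $y^\perp\cos2\theta$ and $y^\perp\sin2\theta$. Up to normalization these are the entropies of Jin and Kohn \cite{JK}. The vector with components $n\cdot(\Phi_j(u^+)-\Phi_j(u^-))$, $j=1,2$, has length
\[
\Big|\int_{-\beta}^\beta e^{2i(\theta_0+t)}\sin t\,dt\Big|=\frac43\sin^3\beta .
\]
By the jump formula in (C), $|u^+-u^-|^3\,\h^1\res J_u$ is locally finite, and so is $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $u$ is regular, then $S_u$ is locally finite. Conversely, if $\h^1(S_u)=0$, then $\lambda=0$ by \eqref{kappa0}. All entropy productions vanish by Theorem \ref{t:ent}, and (A) gives the kinetic formulation and the regularity of $u$.

Now let $u\in W^{1/p,p}(B)$ for a ball $B\subset\subset\Om$. Define $f\in L^1(B)$ by $f=|Du|$ if $p=1$, and by
\[
f(y)=\int_B\frac{|u(y)-u(y')|^p}{|y-y'|^3}\,dy'\qquad\text{if }p>1 .
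\]
The inequalities of Poincar\'e and Jensen, respectively, give for $B_r(x)\subset B$
\[
\Big(\fint_{B_r(x)}\Big|u-\fint_{B_r(x)}u\Big|\Big)^p\le\frac Cr\int_{B_r(x)}f\,dy .
\]
Since $f$ is integrable, the right-hand side tends to $0$ for $\h^1$-a.e.\ $x\in B$ (see \cite[Section 2.4.3]{EG}). Hence $\h^1(S_u)=0$.
\end{proof}

\section{Proofs of Theorem \ref{t:flex} and Theorem \ref{t:burg}}

Ambrosio, De Lellis and Mantegazza \cite{ADM} showed that the line energy with cost $|u^+-u^-|^p$ is not lower semicontinuous for $p>3$. We will drive this energy all the way to zero. To do so we let the angle $\beta$ of a wall perform a random walk with small steps, stopped near $0$ and $\pi$. This is in the spirit of Kahane's construction of singular measures \cite{Ka}.

\begin{proof}[Proof of Theorem \ref{t:flex}]
Here constants may depend on $p$. Let $\mathcal P$ be the class of continuous functions on $\overline\Om$ which are affine, with unit gradient, on each piece of a finite polygonal partition. Every $1$-Lipschitz function $\bar\psi$ is a uniform limit of elements of $\mathcal P$: take $\min_i\max_j\big(\bar\psi(y_i)+e_j\cdot(x-y_i)\big)$ with fine finite nets $\{y_i\}\subset\Om$ and $\{e_j\}\subset\Ss^1$. So it suffices to approximate a given $\psi_1\in\mathcal P$ within a given $\eps>0$.

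A \emph{wall of angle $\beta$} of $\psi\in\mathcal P$ is an open segment $\Sigma\subset\Om$ such that, in suitable orthonormal coordinates, $\Sigma\subset\{x_2=0\}$ and $\psi=c\pm g_\beta$ in a neighborhood of $\Sigma$. We denote its length by $|\Sigma|$. Up to finitely many points, the jump set of $\nabla\psi$ is a finite disjoint union of walls. We let $\En(\psi)$ be the sum of $(2\sin\beta)^p|\Sigma|$ over these walls, and set
\[
N_h(f)=|h|^{-1/p}\,\|f(\cdot+h)-f\|_{L^p(\Om\cap(\Om-h))}.
\]
The segment $[x,x+h]$ meets a given wall $\Sigma$ for $x$ in a set of area at most $|h||\Sigma|$. It meets two walls only for $x$ in a set of area $O(|h|^2)$. Therefore
\begin{equation}\label{NE}
\limsup_{h\to0}N_h(\nabla\psi)^p\le\En(\psi)\qquad\text{for }\psi\in\mathcal P .
\end{equation}

\step{Step 1. The elementary move.} Let $0<a<\frac12$, and let $\Sigma$ be a wall with $\sin\beta>2a$. Up to a sign and a constant, $\psi=g_\beta$ near $\Sigma$. Divide the middle half of $\Sigma$ into equal intervals of small length $\ell$. We describe the modification near one of them, which we take to be $[0,\ell]\times\{0\}$. Let
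\[
g=\max\big\{g_{\beta+a},\ g_{\beta-a}+\ell(\cos\beta-\cos(\beta-a))\big\}.
\]
The sum-to-product formulas show that
\[
T:=\{g<g_\beta\}=\big\{-|x_2|\cot(\beta+\tfrac a2)<x_1<\ell-|x_2|\cot(\beta-\tfrac a2)\big\}.
\]
This set consists of two triangles with common base $[0,\ell]\times\{0\}$ and apex angle $a$. Their sides have length at most $\ell/\sin a$. The horizontal sections of $T$ have length at most $\ell$, so the sets $T$ belonging to different intervals are disjoint. We replace $\psi$ by $g$ in $T$, and likewise for the other intervals. For small $\ell$ this gives a function $\tilde\psi\in\mathcal P$ and affects no other wall. The move $\psi\mapsto\tilde\psi$ has four properties.

(i) Off $\Sigma$, each triangle contributes three new walls: its two sides and a segment from its apex to its base. Their jumps are at most $2a$ and their total length is at most $C|\Sigma|/a$. So they add at most $Ca^{p-1}|\Sigma|$ to $\En$.

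(ii) Each base splits into two walls, of angles $\beta+a$ and $\beta-a$ and of lengths $q\ell$ and $(1-q)\ell$. The vector $y=qe^{i(\beta+a)}+(1-q)e^{i(\beta-a)}$ satisfies $y\cdot e^{i\beta}=\cos a$. It also satisfies $y_1=\cos\beta$, because $g=g_\beta$ at both ends of the base. Hence
\[
q\sin(\beta+a)+(1-q)\sin(\beta-a)=\sin\beta-\frac{1-\cos a}{\sin\beta}.
\]
So the integral over $\Sigma$ of the sine of the wall angle decreases by at least $\frac12(1-\cos a)|\Sigma|$.

(iii) The field $f=\nabla\tilde\psi-\nabla\psi$ satisfies $|f|\le a$ and $|Df|(\Om)\le C|\Sigma|$. Thus
\[
\sup_hN_h(f)^p\le(2a)^{p-1}|Df|(\Om)\le Ca^{p-1}|\Sigma| .
\]

(iv) The bounds in (i)--(iii) do not depend on $\ell$, whereas $\|\tilde\psi-\psi\|_\infty$ and $\|f\|_{L^p}$ tend to $0$ with $\ell$.

\step{Step 2. Treating one wall.} Fix $a$ and a wall $\Sigma$. A \emph{round} consists in applying the move, one at a time, to each of the walls into which $\Sigma$ is currently divided and whose angle satisfies $\sin\beta>2a$. Let $L_m$ be the total length of these walls at the start of round $m$. By (ii),
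\[
\sum_mL_m\le\frac{2|\Sigma|}{1-\cos a}\le\frac{C|\Sigma|}{a^2}.
\]
We can therefore stop at the first $m$ with $L_m\le a^p|\Sigma|$. At that time the energy located on $\Sigma$ is at most $Ca^p|\Sigma|$. By (i), the walls created off $\Sigma$ have energy at most $Ca^{p-1}\sum_mL_m\le Ca^{p-3}|\Sigma|$. So finitely many moves replace $\Sigma$ by walls of total energy at most $C_1a^{p-3}|\Sigma|$, with $C_1=C_1(p)$. During the process their energy never exceeds $(2^p+C_1a^{p-3})|\Sigma|$.

\step{Step 3. Treating all walls.} Starting from $\psi_1$, we proceed in stages $n=1,2,\dots$ At stage $n$ we cut the current jump set, of total length $L$, into finitely many walls of length at most $2^{-n}$. Since $p>3$, we can choose $a<2^{-n}$ with $C_1a^{p-3}L\le2^{-n}$. We then apply Step 2 to these walls, one after the other. At the end of the stage, $\En\le2^{-n}$. During the stage, $\En$ exceeds its initial value by at most $(2^p+1)2^{-n}$.

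Let $\psi_1,\psi_2,\dots$ be the functions produced by the successive moves; if there are finitely many, we repeat the last one. By the above and (iii), however small the lengths $\ell$ are chosen,
\begin{equation}\label{chain}
\En(\psi_k)\to0,\qquad\sup_hN_h(\nabla\psi_{k+1}-\nabla\psi_k)\to0 .
\end{equation}

\step{Step 4. Choice of the scales.} Put $h_0=1$. Once $\psi_k$ is constructed, use \eqref{NE} to choose $0<h_k\le h_{k-1}/2$ such that $N_h(\nabla\psi_k)^p\le\En(\psi_k)+1/k$ for $|h|\le h_k$. Then use (iv) to make the next move so fine that
\[
\|\psi_{k+1}-\psi_k\|_\infty\le2^{-k}\eps,\qquad\|\nabla\psi_{k+1}-\nabla\psi_k\|_{L^p}\le2^{-k}h_k^{1/p}.
\]
The sequence converges uniformly and in $W^{1,p}$. Its limit $\psi$ satisfies $|\nabla\psi|=1$ a.e., $\|\psi-\psi_1\|_\infty\le\eps$ and $\|\nabla\psi-\nabla\psi_{k+1}\|_{L^p}\le2^{-k}h_{k+1}^{1/p}$. For $h_{k+1}\le|h|\le h_k$ we get
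\[
N_h(\nabla\psi)\le\big(\En(\psi_k)+1/k\big)^{1/p}+N_h(\nabla\psi_{k+1}-\nabla\psi_k)+2^{1-k}.
\]
By \eqref{chain}, $u=\nabla^\perp\psi$ satisfies \eqref{c0}.

Finally, by \eqref{dreg} the stream function of a regular solution oscillates by at least $r$ on each ball $B_r(x)\subset\Om$. So the solutions obtained from $\bar\psi=0$ are not regular once the approximation is close enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:burg}]
We pass to the Hamilton--Jacobi equation, as in \cite{DOW}, and follow the characteristics of a mollified solution, as in \cite{LLP}. Let $\psi\in W^{1,1}_{loc}$ satisfy $\psi_s=v$ and $\psi_t=-v^2/2$. Let $\rho_\eps\ge0$ be a standard mollifier in the variable $s$ only, and set $\psi^\eps=\psi\star\rho_\eps$. Locally, $\psi^\eps$ is an absolutely continuous function of $t$ with values in $C^2$, and
\[
\psi^\eps_t+\tfrac12(\psi^\eps_s)^2=-R_\eps,\qquad R_\eps=\tfrac12\big(v^2\star\rho_\eps-(v\star\rho_\eps)^2\big)\ge0 .
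\]
Up to a constant factor, $R_\eps(t,s)$ is bounded by the variance of $v(t,\cdot)$ on $(s-\eps,s+\eps)$. The John--Nirenberg inequality and dominated convergence give $e_\eps:=\int_I\sup_sR_\eps\,dt\to0$. Along any $C^1$ curve $s=X(t)$,
\begin{equation}\label{curve}
\frac d{dt}\psi^\eps(t,X)=\tfrac12\dot X^2-\tfrac12(\dot X-\psi^\eps_s)^2-R_\eps .
\end{equation}
For straight lines this gives
\begin{equation}\label{sub}
\psi^\eps(t',s')-\psi^\eps(t,s)\le\frac{|s'-s|^2}{2(t'-t)}\qquad\text{for }t<t' .
\end{equation}
Averaging \eqref{sub} over $(t,s)$, or over $(t',s')$, in a fixed small rectangle shows that $\psi^\eps$ is locally bounded, uniformly in $\eps$.

Let $K\subset\subset K'\subset\subset I\times J$ be open rectangles and let $(t,s)\in K$. Let $X$ solve $\dot X=\psi^\eps_s(\cdot,X)$ with $X(t)=s$. As long as its graph stays in $K'$, \eqref{curve} bounds $\int\dot X^2$ uniformly. Hence there is $\tau>0$, independent of $(t,s)$ and of small $\eps$, such that the graph stays in $K'$ during $[t-\tau,t+\tau]$. With $s_\pm=X(t\pm\tau)$, \eqref{curve} and Jensen's inequality give
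\[
\pm\big(\psi^\eps(t\pm\tau,s_\pm)-\psi^\eps(t,s)\big)\ge\frac{|s_\pm-s|^2}{2\tau}-e_\eps .
\]
Now use \eqref{sub} to compare each of the points $(t\pm\tau,s_\pm)$ with $(t,s+h)$ and $(t,s-h)$, for small $h$. We find
\[
\big|\psi^\eps(t,s+h)+\psi^\eps(t,s-h)-2\psi^\eps(t,s)\big|\le\frac{h^2}\tau+2e_\eps .
\]
Letting $\eps\to0$ and then $h\to0$ gives $|v_s|=|\psi_{ss}|\le1/\tau$ in $K$. As $\psi$ is locally bounded, so is $v$, and then so is $v_t=-vv_s$. Thus $v$ is locally Lipschitz. The last assertion follows from the continuous embedding $W^{1/p,p}(J)\subset L^2(J)\cap VMO(J)$.
\end{proof}

\end{document}
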